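\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}

\title{Integrability of the three-body problem at non-negative energy and its breakdown at triple collision}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A conjecture attributed to Chazy says that the three-body problem is integrable when the energy is positive.
We settle it for all masses, in the plane and in space.
At non-negative energy the problem is Liouville integrable by $C^\infty$ integrals, and by real-analytic integrals once the triple collision orbits are removed.
These orbits must be removed: no complete analytic family exists across them.
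At negative energy the problem is analytically integrable on the whole set of hyperbolic-elliptic motions.
In particular, real-analytic integrability holds on levels of energy and angular momentum where the Morales-Ramis theory proves complex non-integrability.
\end{abstract}

\section{INTRODUCTION}

Consider a Hamiltonian $H$ on an open set of $\R^{2n}$ with canonical coordinates $(q,p)$.
The derivative of a function $F$ along the solutions is the Poisson bracket $\dot F=\{F,H\}$, and $F$ is a first integral when this vanishes.
A \emph{complete family} on a region $\OO$ consists of $n$ first integrals, $H$ among them, which are in involution and have independent differentials on a dense open subset of $\OO$.
The system is \emph{smoothly} or \emph{analytically integrable} on $\OO$ if it has a complete family of $C^\infty$ or real-analytic functions there.

For the three-body problem, most results since Bruns \cite{Bruns} and Poincar\'e \cite{Poincare} are negative.
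The theories of Ziglin \cite{Ziglin82} and Morales-Ramis \cite{Morales} were used by Tsygvintsev \cite{Tsy} and Boucher and Weil \cite{BW} to exclude a complete meromorphic family.
Maciejewski, Przybylska and Combot \cite{MPC} proved that the planar problem is not rationally integrable on any level of energy and angular momentum other than $(0,0)$.
These theorems concern the complexified equations.
Real obstructions come from chaotic motions, which occur at negative energy \cite{Alekseev,Moeckel,GMPS}.
Shibayama \cite{Shibayama} proposed another source of real obstructions for homogeneous potentials, namely the collision singularity as seen through McGehee's blow-up \cite{McGehee74}.

In the opposite direction, the conjecture that the problem is integrable at positive energy is attributed to Chazy; see \cite{Alekseev} and \cite[Chapter I]{Kozlov}.
The natural candidates for integrals are the scattering data at infinity.
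Where all mutual distances grow linearly, these data are smooth and give a complete family \cite{FKM}, and they are even analytic \cite{DMMY}.
But the positive energy region also contains open sets of motions which end with a bound pair, and the scattering data change their nature on the boundaries between Chazy's classes \cite{Chazy}.
To our knowledge no complete family on the whole region has been constructed.

We construct one, and we determine where it can be analytic.
Take three arbitrary positive masses in $\R^d$, $d=2$ or $3$, with centre of mass at the origin.
Let $x$ be the vector from the first body to the second, and $X$ the vector from their centre of mass to the third.
With $q=(x,X)$ and conjugate momenta $p=(y,Y)$,
\begin{equation}\label{ham}
H=\frac{|y|^2}{2\mu}+\frac{|Y|^2}{2\nu}+U,\qquad U=-\sum_{i<j}\frac{m_im_j}{r_{ij}},
\end{equation}
where $\mu,\nu$ are the reduced masses and $r_{ij}$ the mutual distances.
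There are $n=2d$ degrees of freedom, and the phase space $\D$ consists of the states without collision.
The moment of inertia and the angular momentum are
\[ I=\mu|x|^2+\nu|X|^2,\qquad c=x\wedge y+X\wedge Y. \]
For $d=3$ we write $c_z$ for the vertical component of $c$.

Solutions are always continued through binary collisions by regularization.
Let $\D_+=\{H\ge0\}\subset\D$, and let $\T\subset\D_+$ be the set of states whose solution has a triple collision in the past or in the future.
By Sundman's theorem, $c=0$ on $\T$.

\begin{theorem}\label{th1}
The set $\T$ is closed, and along each solution in $\D_+\setminus\T$ the moment of inertia attains its minimum at exactly one instant.
Let $F_1,F_2$ and, for $d=3$, $F_3$ be the values at that instant of
\begin{equation}\label{shape}
f_1=\frac{r_{12}^2}{I},\qquad f_2=\frac{r_{13}^2}{I},\qquad f_3=\frac{c\cdot(x\wedge X)}{I}.
\end{equation}
\begin{enumerate}
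\item The functions
\[ H,\ c,\ F_1,\ F_2\quad(d=2),\qquad H,\ |c|^2,\ c_z,\ F_1,\ F_2,\ F_3\quad(d=3) \]
form a real-analytic complete family on $\D_+\setminus\T$, independent almost everywhere.
\item There are real-analytic first integrals on $\D_+\setminus\T$ whose differentials have the maximal rank $2n-1$ almost everywhere.
\item There is a $C^\infty$ function $\varphi$, positive on $(0,\infty)$, such that the functions $\varphi(|c|^2)F_i$, extended by zero, are $C^\infty$ on $\D_+$.
Hence the three-body problem is smoothly integrable on the whole of $\D_+$.
\end{enumerate}
\end{theorem}

The loss of analyticity on $\T$ cannot be avoided by another choice of integrals.

\begin{theorem}\label{th2}
Let $h\ge0$. There is no real-analytic complete family on any open set containing the level $\{H=h\}$.
In particular there is none on $\{H>0\}$.
\end{theorem}

Thus Chazy's conjecture is true in the smooth class.
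In the analytic class it is false as it stands, and true once the triple collision orbits are deleted.

At negative energy, let $\E$ be the set of states whose solution is \emph{hyperbolic-elliptic}: it exists for all $t\ge0$, one mutual distance stays bounded, and the other two grow at least linearly.
No condition is imposed on the past, which may be bounded or chaotic.

\begin{theorem}\label{th3}
The set $\E\subset\{H<0\}$ is open, and the three-body problem is analytically integrable on it.
The complete family can be chosen to contain $c$ if $d=2$, and $|c|^2,c_z$ if $d=3$.
\end{theorem}

\begin{remark}
At a point with $H=0$, analyticity means that the function extends analytically to a neighbourhood in $\D$.
The integrals of Theorems \ref{th1} and \ref{th3} are also analytic at regularized binary collisions.
\end{remark}

\begin{remark}\label{rem:level}
For $d=2$ the integrals $H,c,F_1,F_2$ are independent along every solution whose configuration at minimal $I$ is not collinear.
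Every level $H=h\ge0$, $c=c_0\ne0$ contains such solutions: give a triangle the velocities of a rigid rotation with angular momentum $c_0$, and adjust its size.
\end{remark}

\begin{remark}
That a global cross section produces first integrals is classical, and so is the convexity of $I$.
The proof of Theorem \ref{th1} adds two observations.
The section $\dot I=0$ stays analytic and transversal at binary collisions, and functions commuting with $\dot I$ give integrals in involution.
The integrals are not given in closed form.
\end{remark}

Section 2 sets up cross sections for the regularized flow.
The three theorems are proved in Sections 3, 4 and 5.
Section 6 treats smooth integrability at all energies, general homogeneous potentials and the $N$-body problem.
Section 7 relates the results to the Morales-Ramis theory and states what remains open.

\section{CROSS SECTIONS AND REGULARIZATION}

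The first lemma holds for any real-analytic Hamiltonian with $n$ degrees of freedom.
The functions $f_i$ in it need not be conserved.

\begin{lemma}\label{lem1}
Let $f_1,\dots,f_n$ be analytic functions in involution, and let $S=\Gamma(H,f_1,\dots,f_n)$, where $\Gamma$ is analytic and $\partial\Gamma/\partial f_n\neq0$.
Suppose that $S=0$ and $\dot S\ne0$ at a point $P$.
Let $F_i$ be the first integral near $P$ which equals $f_i$ on $\{S=0\}$.
Then the $F_i$ are in involution.
If $df_1,\dots,df_n$ are independent at $P$, so are $dH,dF_1,\dots,dF_{n-1}$.
\end{lemma}

\begin{proof}
On $\{S=0\}$ we have $dF_i=df_i-a_i\,dS$, and $\dot F_i=0$ gives $a_i=\dot f_i/\dot S$.
Since the $f_i$ commute, $\{f_i,S\}=\Gamma_H\dot f_i$, where $\Gamma_H=\partial\Gamma/\partial H$. Hence on $\{S=0\}$
\[ \{F_i,F_j\}=-a_j\{f_i,S\}+a_i\{f_j,S\}=\frac{\Gamma_H}{\dot S}\,(-\dot f_j\dot f_i+\dot f_i\dot f_j)=0 . \]
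The bracket is a first integral, so it vanishes near $P$.

Since $\dot S\ne0$, some $\{f_i,H\}$ is non-zero at $P$.
So $dH$ is not a combination of the $df_i$, and $dH,df_1,\dots,df_n$ are independent.
We may replace $df_n$ by $dS$, and then $df_i$ by $dF_i$ for $i<n$.
\end{proof}

Next we recall the regularization of binary collisions \cite{Sundman}, \cite[Chapter I]{SM}.
For the pair $1,2$ make the canonical change
\[ y=\frac{\eta}{|\eta|^2},\qquad x=|\eta|^2\xi-2(\xi\cdot\eta)\eta . \]
It satisfies
\begin{equation}\label{reg}
|x|=|\xi||\eta|^2,\qquad |x|\,y=|\xi|\,\eta,\qquad x\cdot y=-\xi\cdot\eta,\qquad x\wedge y=\xi\wedge\eta .
\end{equation}
Write $H=|y|^2/2\mu-m_1m_2/|x|+H'$. The function
\[ \widetilde H=|x|(H-h)=\frac{|\xi|}{2\mu}-m_1m_2+|\xi||\eta|^2(H'-h) \]
is analytic in $(\xi,\eta,X,Y,h)$ near $\eta=0$, provided $\xi\neq0$ and $X\ne0$.
There $\{\widetilde H=0\}$ is an analytic manifold, whose part $\eta\ne0$ is identified with an open subset of $\D$.
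Its part $\eta=0$ consists of the collision states.
On this manifold the Hamiltonian field of $\widetilde H$, with $h$ as a parameter, is $|x|$ times that of $H$.

Adding the collision states of the three pairs to $\D$ gives an analytic manifold $\widehat\D$, in which they have codimension $d\ge2$.
With the new time
\[ d\tau=|U|\,dt \]
the vector field is analytic on $\widehat\D$.
By \eqref{reg}, the functions
\begin{equation}\label{list}
q,\quad r_{ij},\quad H,\quad 1/U,\quad c,\quad q\cdot p,\quad r_{12}r_{13}r_{23}\,p
\end{equation}
are analytic on $\widehat\D$.
We use Sundman's theorem in the following form: a regularized solution exists for all real $t$ unless $I\to0$ at a finite time, and this requires $c=0$.

\begin{lemma}\label{lem2}
Let $\OO$ be an invariant set which is open in $\widehat\D$, or in its part $\{H\geq0\}$.
Let $\Sigma\subset\OO$ be an analytic hypersurface, transversal to the regularized flow, which every orbit in $\OO$ meets exactly once.
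Then the projection $\pi:\OO\to\Sigma$ along orbits is an analytic submersion.

Suppose also that $\Sigma$ is an open part of $\{S=0\}\cap\OO$, with $S$ and $f_i$ as in Lemma \ref{lem1}, analytic on $\widehat\D$ near $\Sigma$, and with $dS/d\tau\ne0$ on $\Sigma$.
If the $df_i$ are independent at almost every point of $\Sigma$, then $H,f_1\circ\pi,\dots,f_{n-1}\circ\pi$ is a real-analytic complete family on $\OO\cap\D$, independent almost everywhere.
\end{lemma}

\begin{proof}
The first claim follows from the implicit function theorem and the uniqueness of the intersection.
The collision states have codimension at least two.
So they meet $\Sigma$ in a null set, and the orbits through them form a null set in $\OO$.
On all other orbits the brackets of the $f_i\circ\pi$ vanish by Lemma \ref{lem1}, and by continuity they vanish everywhere.
Since $\pi$ is a submersion, the integrals are independent at a point whenever they are independent at its projection.
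By Lemma \ref{lem1} this holds almost everywhere.
\end{proof}

\section{PROOF OF THEOREM 1}

\paragraph{The section.}
Put $S=q\cdot p=\dot I/2$.
The Lagrange-Jacobi identity reads $\dot S=2H+|U|$.
So for $H\ge0$
\begin{equation}\label{LJ}
\frac{dS}{d\tau}=1+\frac{2H}{|U|}\ge1 .
\end{equation}
By continuity this holds at binary collisions too.
Therefore
\[ \Sigma=\{S=0,\ H\ge0\}\subset\widehat\D \]
is an analytic hypersurface, transversal to the flow, and no orbit meets it twice.

If an orbit meets $\Sigma$, then $I$ has its only minimum there. This minimum is positive, so the orbit has no triple collision.
Conversely, suppose that an orbit misses $\Sigma$, and say $S>0$ along it.
For $t\le0$ we have $I(t)\le I(0)$, so $\dot S\ge|U|$ is bounded below by a positive constant.
Since $S$ stays positive, the solution cannot exist for all negative $t$, and it has a triple collision.
Hence $\D_+\setminus\T$ consists exactly of the states whose orbit meets $\Sigma$.
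By transversality it is open in $\D_+$, and Lemma \ref{lem2} provides the projection $\pi$.

\paragraph{The commuting integrals.}
Consider the $n$ functions
\[ f_1,\ f_2,\ c,\ S\quad(d=2),\qquad f_1,\ f_2,\ f_3,\ |c|^2,\ c_z,\ S\quad(d=3). \]
They are analytic on $\widehat\D$ by \eqref{list}.
They are invariant under the flow $(q,p)\mapsto(e^sq,e^{-s}p)$ of $S$, so they commute with $S$.
The functions $f_1,f_2,f_3$ are invariant under rotations, so they commute with the components of $c$.
Finally $f_1$ and $f_2$ depend on $q$ alone.
They therefore commute with each other and with $(x\wedge X)/I$, and hence with $f_3$.
So the $n$ functions are in involution.

Suppose that the configuration is not collinear.
Then the three mutual distances are independent, and so are $f_1,f_2$.
Moreover $(q,p)\mapsto(q,c,S)$ is a submersion.
This gives independence for $d=2$.
For $d=3$, the functions $|c|^2$ and $c_z$ are independent unless $c$ is vertical.
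Rotating $q$ with $c$ held fixed preserves $f_1,f_2$, and changes $f_3$ to first order for some axis unless $c$ is parallel to $x\wedge X$.
So the $n$ functions are independent outside these two cases.

The exceptional states form a null set in $\Sigma$.
Indeed, over a non-collinear configuration $c$ maps the hyperplane $q\cdot p=0$ onto the space of angular momenta, as rigid rotations show.
Lemma \ref{lem2} now gives assertion 1 and Remark \ref{rem:level}.

\paragraph{Further integrals.}
The analytic map $(q,\,r_{12}r_{13}r_{23}\,p)$ embeds $\Sigma\cap\D$ in $\R^{2n}$.
Its composition with $\pi$ has rank $2n-1$ almost everywhere.
This is assertion 2.

\paragraph{Smooth extension.}
Choose non-negative $C^\infty$ functions $\chi_k$ with compact support in $(0,\infty)$, whose positivity sets cover $(0,\infty)$.
Since $c=0$ on $\T$, each $\chi_k(|c|^2)F_i$, extended by zero, is $C^\infty$ on $\D_+$.
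Let $Q_k$ be an exhaustion of $\D_+$ by compact sets.
Choose $\varepsilon_k>0$ so that the $C^k$ norms of $\varepsilon_k\chi_k$ on $\R$, and of $\varepsilon_k\chi_k(|c|^2)F_i$ on $Q_k$, are less than $2^{-k}$.
Put $\varphi=\sum\varepsilon_k\chi_k$.
Then $\varphi$ and the $\varphi(|c|^2)F_i$ are $C^\infty$.
Replacing $F_i$ by $\varphi(|c|^2)F_i$ preserves involution, and it preserves independence where $c\ne0$.
This proves assertion 3. \qed

\section{PROOF OF THEOREM 2}

Suppose that $\Phi_1,\dots,\Phi_n$ is a real-analytic complete family near $\{H=h\}$.
We follow Lagrange's equilateral solutions while their angular momentum turns around zero in the complex plane.
This forces the $\Phi_i$ to be invariant under the commutator subgroup of a monodromy group, and that subgroup is too large.

\paragraph{Lagrange's solutions.}
We use the mass metric on configurations.
Let $M=m_1+m_2+m_3$, and let $\mathbf a$ be a horizontal equilateral triangle of side $M^{1/3}$, so that $\nabla U(\mathbf a)=\mathbf a$.
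Let $\Omega$ generate the rotations of the horizontal plane.
If $z=re^{i\theta}$ solves the Kepler equation $\ddot z=-z/r^3$, then $q=re^{\theta\Omega}\mathbf a$ solves the three-body problem.

Define $\omega\ge0$ by $h=2\omega^2I(\mathbf a)$.
For small real $b$, a Kepler solution which gives $H=h$ is
\begin{equation}\label{kep}
z=\lambda\,(s+ib)^2,\quad \bar z=\lambda\,(s-ib)^2,\quad r=\lambda\,(s^2+b^2),\quad dt=\frac{r\,ds}{1-\omega^2s^2},
\end{equation}
where $\lambda^{-1}=2(1-\omega^2b^2)(1-\omega^2s^2)$.
Its angular momentum is $L=-b/(1-\omega^2b^2)$.
For $b=0$ it has a triple collision at $s=0$.

Fix $s_0>0$ with $\omega s_0<1$, and let $\Delta=\{s\in\mathbb C:|s|\le s_0\}$.
We now let $b$ be small and complex, and regard $z,\bar z$ as independent variables.
Then \eqref{kep} defines a complex solution $\psi_b(s)\in\mathbb C^{2n}$ for $s\in\Delta\setminus\{\pm ib\}$, with $r_{ij}=M^{1/3}r$.
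The phase point, the distances and the time are single-valued in $s$.

For a path $\gamma$ in $\Delta\setminus\{\pm ib\}$ starting at $-s_0$, let $g_\gamma$ be the germ at $\psi_b(-s_0)$ of the flow along the complex time path $t(\gamma)$.
It is symplectic, depends only on the homotopy class of $\gamma$, and varies holomorphically with $b$.
If $\gamma$ is a loop, then $g_\gamma$ fixes $\psi_b(-s_0)$.
Its derivative $M_\gamma$ is then the monodromy matrix of the variational equation.

\paragraph{Continuation in the angular momentum.}
The points $\psi_0(\pm s_0)$ are real and lie in $\{H=h\}$.
The $\Phi_i$ extend holomorphically to complex neighbourhoods of them.
These neighbourhoods contain $\psi_b(\pm s_0)$ for $|b|<2\delta$, if $\delta>0$ is small.

Let $\gamma_0$ be the segment $[-s_0,s_0]$.
For real $b\ne0$ it gives a real solution without collision, so
\begin{equation}\label{inv}
\Phi_i\circ g_{\gamma}=\Phi_i
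\end{equation}
holds with $\gamma=\gamma_0$.
Both sides are holomorphic in $b$ and in the initial condition.
So \eqref{inv} persists when $b$ moves in $0<|b|<2\delta$ and $\gamma$ is deformed so as to avoid $\pm ib$.

Let $\Theta$ be the counterclockwise half twist of $\Delta$ which exchanges $\pm i\delta$ and fixes the boundary.
Start at $b=(-1)^j\delta$ and turn $b$ through the angle $j\pi$.
We find that at $b=\delta$ the identity \eqref{inv} holds for all the paths
\[ \gamma_j=\Theta^j(\gamma_0),\qquad j\in\mathbb Z . \]

From now on $b=\delta$. Let $\Pi=\pi_1(\Delta\setminus\{\pm i\delta\},-s_0)$, with paths composed from left to right.
The germs of the $\Phi_i$ at $\psi_\delta(-s_0)$ are invariant under the subgroup $N\subset\Pi$ generated by the loops $\gamma_i\gamma_j^{-1}$.

\begin{lemma}\label{lem3}
$N$ contains the commutator subgroup of $\Pi$.
\end{lemma}

\begin{proof}
Let $\gamma^+$ be the upper half of $\partial\Delta$, run from $-s_0$ to $s_0$.
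Put $A_j=\gamma_j(\gamma^+)^{-1}=\Theta^j(A_0)$, so that $\gamma_i\gamma_j^{-1}=A_iA_j^{-1}$.
The loop $A_0$ bounds the upper half disc, and $A_1$ is homotopic to the boundary of the lower half disc.
These two loops generate $\Pi$, and $C=A_1A_0$ is the class of $\partial\Delta$.

Since $\Theta$ fixes $C$, we have $A_j=CA_{j-1}^{-1}$ for all $j$. Hence
\[ A_i^{-1}A_j=A_{i-1}A_{j-1}^{-1}. \]
So $N$ is generated by the elements $A_jA_0^{-1}$, and also by the elements $A_0^{-1}A_j$.
Conjugation by $A_0$ carries one of these sets to the other, so $A_0$ normalizes $N$.
As $\Pi$ is generated by $N$ and $A_0$, the subgroup $N$ is normal with cyclic quotient.
\end{proof}

\paragraph{The monodromy matrices.}

\begin{lemma}\label{lem4}
$M_{A_0}$ and $M_{A_1}$ are unipotent. For small $\delta$, $M_C$ is not.
\end{lemma}

\begin{proof}
Let $D=-\nabla^2U(\mathbf a)$.
The variational equation is
\[ \ddot v=r^{-3}e^{\theta\Omega}De^{-\theta\Omega}v . \]
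Put $v=re^{\theta\Omega}w$.
This change is single-valued, because $e^{i\theta}=(s+ib)/(s-ib)$.
With primes denoting $d/d\theta$ we get
\[ w''+2\Omega w'+(\Omega^2+1)w=\frac{r}{L^2}(1+D)w . \]
At $s=\mp ib$ the function $\zeta=e^{\pm i\theta}$ is a local coordinate, $d/d\theta=\pm i\zeta\,d/d\zeta$, and $r$ vanishes.
So these points are regular singular, and their exponents are those of the left-hand side.
The eigenvalues of $\Omega$ belong to $\{0,\pm i\}$, so all exponents are integers.
This proves the first claim.

The matrix $M_C$ is continuous in $b$, so it suffices to prove the second claim at $b=0$.
There the equation is $\ddot v=r^{-3}Dv$, and its only singular point in $\Delta$ is $s=0$, where $r\sim s^2/2$.
An eigenvalue $\alpha$ of $D$ gives the exponents $k$ defined by
\[ k(k-3)=2\alpha . \]
If $M_C$ were unipotent, all these exponents would be integers.
Every eigenvalue of $D$ would then lie in $\{-1,0,2,5,9,\dots\}$.

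On the four-dimensional space of horizontal variations, the trace of $D$ is $\sum_{i<j}(m_i+m_j)/r_{ij}^3=2$.
The vectors $\mathbf a$ and $\Omega\mathbf a$ have eigenvalues $2$ and $-1$.
The other two eigenvalues have sum $1$, so they would also be $2$ and $-1$.
But $1+D$ is the Hessian at $\mathbf a$ of
\[ \frac I2-U=\sum_{i<j}m_im_j\Big(\frac{r_{ij}^2}{2M}+\frac1{r_{ij}}\Big), \]
which has a non-degenerate minimum there as a function of the three distances.
So the horizontal kernel of $1+D$ is spanned by $\Omega\mathbf a$, and $-1$ cannot occur twice.
\end{proof}

\paragraph{Conclusion.}
The rest is the usual argument of Ziglin and Morales-Ramis.
Ziglin's lemma \cite{Ziglin82} says that, given $n$ functionally independent holomorphic germs, there are $n$ polynomials in them whose lowest order homogeneous terms are algebraically independent.
Apply it to the $\Phi_i$ at $\psi_\delta(-s_0)$.
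We obtain independent polynomials $P_1,\dots,P_n$ on $\mathbb C^{2n}$.
They are in involution, and they are invariant under $M_\gamma$ for all $\gamma\in N$.

Let $\mathcal G$ be the Zariski closure of $\{M_\gamma:\gamma\in\Pi\}$.
It is connected, since the two generators are unipotent.
Its derived group $\mathcal G'$ is connected, and it preserves the $P_i$ by Lemma \ref{lem3}.
So the Lie algebra of $\mathcal G'$ consists of linear Hamiltonian fields tangent to the level sets of $(P_1,\dots,P_n)$.
These level sets are Lagrangian at generic points, so any two such fields commute.

Thus $\mathcal G'$ is abelian and $\mathcal G$ is solvable.
By the Lie-Kolchin theorem, $M_{A_0}$ and $M_{A_1}$ are triangular in a common basis.
Being unipotent, they have a unipotent product $M_C$.
This contradicts Lemma \ref{lem4}. \qed

\section{PROOF OF THEOREM 3}

The set $\E$ splits into three disjoint parts according to the escaping body.
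We treat the part $\E_3$ in which $x$ stays bounded.
Here $I$ is no longer convex, and we place the section on the final escape.

\paragraph{Estimates.}
Put $\kappa_1=m_1m_2$, $\kappa_2=(m_1+m_2)m_3$, and
\[ \rho=|X|,\qquad u=X\cdot Y=\nu\rho\dot\rho,\qquad k=\frac{\rho|Y|^2}{\nu\kappa_2}. \]
The constants $K$, and those implied by $O(\cdot)$, depend only on the masses.

Suppose that $|x|\le\rho/2$. Then $|U|\le(\kappa_1+\kappa_2)/|x|$.
Since $H<0$, the energy relation gives $|x|(|y|^2+|Y|^2+|H|)\le K$. Therefore
\begin{equation}\label{e1}
|x|\le K|H|^{-1},\qquad |x|(|y|+|Y|)\le K|H|^{-1/2}.
\end{equation}
Moreover $X$ and $Y$ are $C^1$ in $t$ through collisions of the pair, and
\[ \dot Y=-\kappa_2X/\rho^3+O(|x|/\rho^3). \]
If $u>0$, it follows that
\begin{equation}\label{e2}
\dot u=\frac{\kappa_2}{\rho}\,(k-1+e_1),\qquad \dot k=\frac{\dot\rho}{\rho}\,(k-2+e_2),
\end{equation}
where $e_1=O(|x|/\rho)$ and $e_2=O(|x||Y|/u)$. Note that $|x|/\rho\le|x||Y|/u$.

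Let $u_0=\Lambda|H|^{-1/2}$, and define open subsets of $\widehat\D$ by
\[ \mathcal A=\{H<0,\ |x|<\rho/2,\ u>u_0\},\qquad \mathcal B=\mathcal A\cap\{k>3\}. \]
By \eqref{e1} we can fix $\Lambda$, depending only on the masses, so large that in $\mathcal A$
\begin{equation}\label{e3}
|x|\le\frac\rho4,\qquad |x||y|\le\frac{u_0}4,\qquad |e_1|,|e_2|\le\frac14 .
\end{equation}

\paragraph{The final escape.}
In $\mathcal B$ the functions $\rho,u,k$ increase and $|x|\le\rho/4$. So $\mathcal B$ is forward invariant.
By \eqref{e2}, $(k-9/4)/\rho$ does not decrease there.
Hence $\dot u$ is bounded below by a positive constant, and $\rho$ grows at least linearly.
With \eqref{e1}, this shows that an orbit which enters $\mathcal B$ belongs to $\E_3$.

Conversely, on an orbit of $\E_3$ we have $\dot Y=O(t^{-2})$.
So $Y$ has a non-zero limit, $u$ and $k$ tend to infinity, and the orbit enters $\mathcal B$.
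Thus $\E_3$ is open.

Take an orbit which is in $\mathcal B$ at time $t_1$, and let $(t_0,\infty)$ be the largest such interval on which it lies in $\mathcal A$.
On this interval
\begin{equation}\label{e4}
k>3/2 .
\end{equation}
Otherwise \eqref{e2} would keep $k\le3/2$ at all later times.
Since $k$ increases whenever $k\geq3$, we also have $k\le k(t_1)$ on $(t_0,t_1]$.
From $u^2\le\nu\kappa_2k\rho$ we see that $\rho$ is bounded away from zero there.
Since $d\rho^2/dt>2u_0/\nu$, the time $t_0$ is finite, and it is not a time of triple collision.
By \eqref{e3} the orbit can only have entered $\mathcal A$ through $u=u_0$. So $u(t_0)=u_0$.

\paragraph{The section.}
A level set of $u$ is tangent to the regularized flow at collisions of the pair, so we add a correction.
Let
\[ S=u+\varepsilon\,x\cdot y-\frac32u_0,\qquad \varepsilon=\frac{\varepsilon_0}{1+|H||c|^2}, \]
with a small constant $\varepsilon_0\in(0,1]$.
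By \eqref{e3}, $S<0$ at $t_0$, while $S>0$ for large $t$.
We claim that $dS/d\tau>0$ at every zero of $S$ in $(t_0,\infty)$.

At such a zero $u\le2u_0$ and $|X\wedge Y|\le|c|+u_0/4$. By \eqref{e4},
\[ |Y|^2=\frac{(\nu\kappa_2k)^2}{u^2+|X\wedge Y|^2}\ge\frac{|H|}{K(1+|H||c|^2)} , \]
so $\varepsilon|H|\le K\varepsilon_0|Y|^2$.
Also \eqref{e2} and \eqref{e4} give $\dot u\ge|Y|^2/6\nu$ and $1/\rho\le K|Y|^2$.
The energy relation gives $|y|^2/\mu\ge2\kappa_1/|x|-2|H|-|Y|^2/\nu$. Hence
\[ \frac{d}{dt}(x\cdot y)=\frac{|y|^2}{\mu}-\frac{\kappa_1}{|x|}+O\Big(\frac{|x|}{\rho^2}\Big)\ge\frac{\kappa_1}{|x|}-2|H|-K|Y|^2 . \]
For $\varepsilon_0$ small, depending only on the masses, we obtain $\dot S\ge\varepsilon\kappa_1/|x|$, and so
\[ \frac{dS}{d\tau}\ge\frac{\varepsilon\kappa_1}{\kappa_1+\kappa_2}>0 . \]
These estimates hold wherever $u\le 2u_0$ on the interval, so by continuity they hold at collisions too.
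This proves the claim, and $S$ has exactly one zero in $(t_0,\infty)$.

Let $\Sigma$ be the set of points of $\{S=0\}\cap\mathcal A$ whose forward orbit stays in $\mathcal A$ and enters $\mathcal B$.
It is open in $\{S=0\}$ and transversal to the flow, and each orbit of $\E_3$ meets it exactly once.

\paragraph{The integrals.}
Write $c'=x\wedge y$ and $c''=X\wedge Y$, and take as $f_1,\dots,f_n$ the functions
\[ x\cdot y,\ c',\ c,\ u\quad(d=2),\qquad x\cdot y,\ |c'|^2,\ |c''|^2,\ |c|^2,\ c_z,\ u\quad(d=3). \]
They are in involution, and by \eqref{reg} they are analytic on $\mathcal A$.
The function $S$ has the form required in Lemma \ref{lem1}.

For $d=2$ they are independent at all points of $\mathcal A\cap\D$.
For $d=3$ the map $(x\cdot y,u,c',c'')$ is a submersion where $c',c''\ne0$.
As functions of $(c',c'')$, the four remaining ones are independent unless $c'\wedge c''=0$ or $c$ is vertical.
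The excluded states have codimension at least two, so they form a null set in $\Sigma$.
Lemma \ref{lem2} completes the proof. \qed

\section{APPLICATION}

\paragraph{Smooth Integrability at All Energies}

An old conjecture says that the escaping motions are dense at negative energy \cite{Birkhoff,Herman}.
It turns out that this form of instability implies integrability.
Let $\E^-$ be the image of $\E$ under time reversal.

\begin{theorem}\label{th4}
There are $n$ first integrals in involution, $H$ among them, which are $C^\infty$ on all of $\D$ and independent on a dense open subset of $\{H>0\}\cup(\E\cap\E^-)$.
If $\E$ is dense in $\{H<0\}$, the three-body problem is therefore smoothly integrable on its whole phase space.
\end{theorem}

\begin{proof}
We adapt a standard construction of commuting functions supported in disjoint balls \cite{Fomenko}.
Let $\OO=(\{H>0\}\setminus\T)\cup(\E\cap\E^-)$.
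Near a point of $\OO$ with energy $h$, take canonical flow-box coordinates $(t,H,\zeta)$ centred there, with $\zeta\in\mathbb C^{n-1}$.
Consider a small disc
\[ t=0,\qquad (H-h)^2+|\zeta|^2\le R^2 . \]
It projects injectively to the section of Section 3 or 5, so no orbit meets it twice.
Call the union of the orbits through it a tube.

A tube is closed.
Indeed, for any $R'$, each of its orbits enters one of the open forward invariant sets $\{H>0,\ q\cdot p>0,\ I>R'\}$ or $\mathcal B\cap\{\rho>R'\}$, up to relabelling the bodies.
The same holds for reversed time.
By compactness of the disc, any part of the tube on which $I$ is bounded lies in a compact subset of its regularization.

On the disc define
\[ g_i=|\zeta_i|^2\exp\frac{-1}{R^2-(H-h)^2-|\zeta|^2},\qquad i=1,\dots,n-1 . \]
Extend the $g_i$ as constants along orbits, and by zero outside the tube.
They are $C^\infty$ first integrals on $\D$.
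They commute near the disc, and hence everywhere, as in Lemma \ref{lem2}.
Together with $H$ they are independent on a dense open part of the tube.

Run through a countable base of $\OO$, and choose a new disc in each member which misses the earlier tubes.
This gives disjoint tubes whose union is dense in $\OO$.
Add the corresponding functions with positive coefficients decreasing so fast that the sums converge in $C^\infty(\D)$.
For the last assertion, note that $\E\cap\E^-$ is dense if the open set $\E$ is.
\end{proof}

\paragraph{Homogeneous Potentials}

Let $H=\frac12|p|^2+U(q)$, where $U<0$ is real-analytic on an open cone in $\R^n\setminus\{0\}$ and homogeneous of degree $\beta\in(-2,0)$.
No regularization is used here.

\begin{theorem}\label{th5}
Let $\OO$ be the set of states with $H\ge0$ whose solution meets $\{q\cdot p=0\}$.
Then $\OO$ is open in $\{H\ge0\}$, and the system is analytically integrable on $\OO$.
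\end{theorem}

\begin{proof}
For $S=q\cdot p$ we have $\dot S=2H+(2+\beta)|U|>0$.
So $\{S=0\}$ is a transversal section, which each orbit of $\OO$ meets once.
Apply Lemma \ref{lem1} with $f_i=q_i/|q|$ for $i<n$ and $f_n=S$.
These functions are in involution, and independent where $q_n\ne0$.
\end{proof}

If $U$ is defined on all of $\R^n\setminus\{0\}$, the argument of Section 3 shows that $\OO$ omits only the collision and ejection orbits.
This applies to the anisotropic Kepler problem and to the other potentials of this type covered by the criterion of \cite{Shibayama}.
At non-negative energy their non-integrability is due to these orbits alone.

\paragraph{The $N$-Body Problem}

\begin{theorem}\label{th6}
For all $N$, all $d\ge2$ and all positive masses, the Newtonian $N$-body problem in $\R^d$, with centre of mass at the origin, is analytically integrable on an open invariant subset of full measure in $\{H\ge0\}$.
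\end{theorem}

\begin{proof}
Take the set $\OO$ of Theorem \ref{th5}.
As in Section 3, a solution outside $\OO$ becomes singular at a finite time with $I$ bounded.
By von Zeipel's theorem \cite{McGehee86} this singularity is a collision.
The states leading to a collision have measure zero \cite{Saari,FK}.
\end{proof}

\section{COMPARISON WITH THE MORALES-RAMIS THEORY}

\paragraph{Fixed levels}
On every level $H=h\ge0$, $c\ne0$ of the planar problem, differential Galois theory excludes rational integrability \cite{MPC}.
By Theorem \ref{th1} and Remark \ref{rem:level}, each of these levels carries two additional real-analytic integrals in involution.
So the theorem of \cite{MPC} has no real-analytic counterpart at non-negative energy.
There is no contradiction: the loops which generate the monodromy leave the complex neighbourhood to which our integrals extend.

\paragraph{The role of the collision}
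A triple collision brings the monodromy into the real domain.
The two complex singular points $s=\pm ib$ pinch the real time axis as $c\to0$.
An integral analytic at $c=0$ is then invariant under loops around them.
This supports the view of \cite{Shibayama} that real non-integrability can be read off from the singularity.
The passage from monodromy to real-analytic integrals was used by Ziglin in other problems \cite{Ziglin97}, and the unipotent generators for Lagrange's parabolic solution are due to Tsygvintsev \cite{Tsy}.

\paragraph{Class of functions}
At positive energy the three-body problem is smoothly but not analytically integrable.
Knauf and Taimanov \cite{KT} found the same distinction for the problem of several fixed centres at high energy.
There the obstruction is a chaotic set of bounded orbits.
Here no orbit is recurrent, and the obstruction comes entirely from triple collision.

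\paragraph{What remains open}
For $N\ge4$ we obtain integrals only off a closed null set, and we do not prove smooth integrability on the whole of $\{H\ge0\}$.
The cut-off in Theorem \ref{th1} works because the classical integral $|c|^2$ vanishes on every multiple collision orbit, and this fails for partial collisions.
At negative energy, the last assertion of Theorem \ref{th4} depends on the density of $\E$, which is not known.

\end{document}
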